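\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Exact correlation length of one-dimensional bosons\\[4pt] at finite temperature}

\vspace{30pt}
{\bf Abstract}\\[10pt]
\parbox{12.5cm}{We study the field correlation function of the repulsive one-dimensional Bose gas at positive temperature in the thermodynamic limit. For every coupling constant, temperature and chemical potential, we prove that it is asymptotic to a single exponential, and we determine the correlation length exactly from an equation of Yang--Yang type. At low temperature, this gives the value predicted by conformal field theory.}
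\end{center}

\section{Introduction}

The Bethe ansatz describes the spectrum of a quantum integrable model and, through the method of Yang and Yang \cite{YY}, its thermodynamics. Correlation functions are a harder matter \cite{KBI}. At positive temperature they should decay exponentially, so the first quantity one wants to know is the correlation length. There is a long-standing prediction for it: correlation lengths come from ``excited'' solutions of the nonlinear equation whose basic solution gives the free energy. We prove this prediction for the leading decay of the field correlation function of the Lieb--Liniger model \cite{LL}.

The model lives on a circle of length $L$ and has the Hamiltonian
\begin{equation}\label{Ham}
H=\int_0^L\big(\partial_x\Psi^\dagger\partial_x\Psi+c\,\Psi^\dagger\Psi^\dagger\Psi\Psi\big)\,\dd x ,
\end{equation}
where $\Psi$ is a canonical Bose field. Let $\mathbf N$ be the particle number operator, $h$ the chemical potential and $T=1/\beta$ the temperature. We set
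\begin{equation}\label{traces}
Z_L=\tr e^{-\beta(H-h\mathbf N)},\qquad
F_L(x)=\tr\Big(e^{-\beta(H-h\mathbf N)}\Psi^\dagger(x)\Psi(0)\Big).
\end{equation}

Our starting point is the work of Slavnov \cite{S24}, who computed the ground state correlation functions for $c<0$. He singled out two situations in which his sums over partitions no longer collapse: repulsion and positive temperature. We treat the two together. For the grand canonical problem there is in fact no choice of sign, because for $c<0$ the $N$-particle ground state energy is of order $-N^3$ and the traces \eqref{traces} diverge. Thus $c>0$ below.

For $c=\infty$ the correlation function is expressed through a Fredholm determinant, and its asymptotics was found in \cite{IIK}; see \cite{GKMW} for recent work on the dynamical case. For finite $c$, nonlinear integral equations for the decay rates were derived with auxiliary quantum fields in \cite{S99}, and from series of multiple integrals, for densities, in \cite{KMS}. P\^a\c tu and Kl\"umper \cite{PK} obtained such equations for both fields and densities as a continuum limit of the quantum transfer matrix of the $XXZ$ chain. Their work is the closest to ours. All these derivations involve unproved exchanges of limits or convergence assumptions. For the $XXZ$ chain itself, the quantum transfer matrix has been treated rigorously at high temperature \cite{GGKS}, and a part of its spectrum has been constructed at low temperature \cite{FGK}. To our knowledge, no formula for a thermal correlation length of the model \eqref{Ham} has been proved for any $0<c<\infty$.

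Our first result gives the form of the asymptotics.

\begin{thm}\label{T1}
Let $c>0$, $T>0$, $h\in\R$. The limit $\langle\Psi^\dagger(x)\Psi(0)\rangle=\lim_{L\to\infty}F_L(x)/Z_L$ exists for all $x>0$. There are $A,\xi,\delta\in(0,\infty)$ such that
\begin{equation}\label{main}
\langle\Psi^\dagger(x)\Psi(0)\rangle=A\,e^{-x/\xi}\big(1+O(e^{-\delta x})\big),\qquad x\to\infty .
\end{equation}
The correlation length $\xi$ is a real analytic function of $(h,c)$.
\end{thm}

To say what $\xi$ is, we introduce
\begin{equation*}
w(\lambda)=e^{-\beta(\lambda^2-h)},\quad S(\lambda)=\frac{\lambda-ic}{\lambda+ic},\quad
K(\lambda)=\frac{2c}{\lambda^2+c^2},\quad (\K f)(\lambda)=\int_\R K(\lambda-u)f(u)\frac{\dd u}{2\pi}.
\end{equation*}
The Yang--Yang equation, and the pressure divided by $T$, are
\begin{equation}\label{YY}
a_0=w\,e^{\K\log(1+a_0)},\qquad p_0=\frac1{2\pi}\int_\R\log(1+a_0(u))\,\dd u .
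\end{equation}
We call two entire functions $Q_+$, $Q_-$ a \emph{$Q$-pair} if
\begin{equation}\label{QQ}
Q_+(\lambda)Q_-(\lambda)-w(\lambda)\,Q_+(\lambda+ic)\,Q_-(\lambda-ic)=1,
\end{equation}
and $\lambda^{\mp1}Q_\pm(\lambda)\to1$ as $\lambda\to\infty$ in every half-plane $\pm\Im\lambda\ge-s$. Each $Q$-pair defines a number $p$ by $Q_+(\lambda)=\lambda+ip+o(1)$ as $\lambda\to+i\infty$ (see proposition~\ref{P-rep}).

\begin{thm}\label{T2}
Let $c>0$ and $T>0$.

{\rm(i)} There is $h_0<0$ such that for $h<h_0$ the system
\begin{equation}\label{NLIE}
a(u)=w(u)\,S(i\kappa-u)\,e^{(\K\log(1+a))(u)},\qquad
\beta(\kappa^2+h)+\big(\K\log(1+a)\big)(i\kappa)=0
\end{equation}
has exactly one solution with $\kappa>0$ and $|a|\le1/2$ on $\R$. It comes from a $Q$-pair, for which
\begin{equation}\label{p-dil}
1+a=Q_+Q_-,\qquad p=-\kappa+\frac1{2\pi}\int_\R\log(1+a(u))\,\dd u .
\end{equation}

{\rm(ii)} This pair extends to a real analytic family of $Q$-pairs defined for all $h\in\R$. For every $h\in\R$,
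\begin{equation}\label{xi}
\frac1\xi=p_0-p .
\end{equation}
\end{thm}

Equations \eqref{NLIE} are of the form found in \cite{PK}. Relation \eqref{QQ} expresses the same thing without reference to a contour, so it keeps its form when zeros of $1+a$ cross the real axis.

\begin{thm}\label{T3}
Let $c>0$, $h>0$, and let $D$ be the density of the ground state. Then
\begin{equation}\label{lowT}
\frac1\xi=\frac{T}{4D}+O(T^2),\qquad T\to0 .
\end{equation}
\end{thm}

The leading term is the value $\pi T/(2v\mathcal K)$ predicted by the Luttinger liquid and conformal field theories \cite{Hal,KBI}, since the sound velocity $v$ and the Luttinger parameter $\mathcal K$ satisfy $v\mathcal K=2\pi D$.

We do not sum form factors. Instead we show that $\xi$ is determined by the part of $Z_L$ in which the world lines wind once around the circle. This uses a renewal structure in the spirit of Ornstein--Zernike theory \cite{CIV}. That part of $Z_L$ depends only on the spectrum. For a dilute gas we compute it by the tree expansion of Kostov, Serban and Vu \cite{KSV}, applied to the exponentially small terms which are dropped there. We then continue in $h$. Analytic continuation of such equations goes back to Dorey and Tateo \cite{DT}, and \eqref{QQ} is a quantum Wronskian relation of the kind used in \cite{BLZ,Zam}.

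Section~\ref{S-BA} collects the Bethe ansatz input and the basic properties of $Q$-pairs. Section~\ref{S-Rep} gives path representations for the traces \eqref{traces}, from which theorem~\ref{T1} is deduced in section~\ref{S-As}. The special case of a dilute gas is solved in section~\ref{S-Dil}. Theorems~\ref{T2} and~\ref{T3} are proved in section~\ref{S-CL}. Two longer arguments are deferred to the appendices.

\section{Bethe ansatz}\label{S-BA}

\subsection{Notation}

Integrals without limits are over $\R$, and finite sets of parameters carry a bar. We write $z=e^{\beta h}$ and $\vartheta(\lambda)=2\arctan(\lambda/c)$, so that $S=-e^{i\vartheta}$ and $\vartheta'=K$. The letters $C$ and $\delta$ denote positive constants which may change from line to line.

The zero of $S$ cancels one pole of $K$:
\begin{equation}\label{KS}
K(\lambda)S(\lambda)=\frac{2c}{(\lambda+ic)^2},\qquad\text{and}\qquad |S|\le1,\quad |KS|\le\frac2c\quad\text{for }\Im\lambda\ge0 .
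\end{equation}
On the real axis, $\K$ is the Poisson integral at height $c$. In particular,
\begin{equation}\label{Knorm}
\|\K f\|_\infty\le\|f\|_\infty,\qquad \|\K f\|_\infty\le\|f\|_1/(\pi c).
\end{equation}

\subsection{Spectrum and pressure}

We use two known results. First, for any distinct $I_1,\dots,I_N\in\mathbb Z+(N-1)/2$, the Bethe equations
\begin{equation}\label{BE}
L\lambda_j+\sum_{l=1}^N\vartheta(\lambda_j-\lambda_l)=2\pi I_j,\qquad j=1,\dots,N,
\end{equation}
have a unique real solution \cite{YY}. The corresponding states have energy $\sum\lambda_j^2$ and momentum $\sum\lambda_j$, and they form an orthogonal basis of the $N$-particle space \cite{Dor}. Second, for all $c,T>0$ and $h\in\R$, equation \eqref{YY} has a positive solution with $a_0/w$ bounded, and \cite{YY,DLP,Dor}
\begin{equation}\label{press}
\lim_{L\to\infty}L^{-1}\log Z_L=p_0 .
\end{equation}
This solution is unique, because the derivative of $v\mapsto\log(1+we^v)$ is bounded by a constant smaller than $1$ when $v$ is bounded.

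\subsection{Properties of $Q$-pairs}

Here $h$ may be complex. For a $Q$-pair we set
\begin{equation}\label{a-def}
a(\lambda)=w(\lambda)Q_+(\lambda+ic)Q_-(\lambda-ic)=Q_+(\lambda)Q_-(\lambda)-1 .
\end{equation}
This function has Gaussian decay in every horizontal strip. Let $\Gamma=\R+i\sigma$ be a line free of zeros of $1+a$. Let $\bar k^+$ be the zeros of $Q_+$ above $\Gamma$, and $\bar k^-$ the zeros of $Q_-$ below $\Gamma$, counted with multiplicity. Both sets are finite.

\begin{prop}\label{P-rep}
For $\pm(\Im\lambda-\sigma)>0$,
\begin{equation}\label{logder}
\pm\frac{Q_\pm'(\lambda)}{Q_\pm(\lambda)}=\sum_{k\in\bar k^+}\frac1{\lambda-k}-\sum_{k\in\bar k^-}\frac1{\lambda-k}
+\frac1{2\pi i}\int_\Gamma\frac{\dd\log(1+a(u))}{u-\lambda}.
\end{equation}
Moreover,
\begin{align}
1&=\#\bar k^+-\#\bar k^--\frac1{2\pi i}\int_\Gamma\dd\log(1+a),\label{count}\\
p&=i\sum_{k\in\bar k^+}k-i\sum_{k\in\bar k^-}k-\frac1{2\pi}\int_\Gamma u\,\dd\log(1+a(u)),\label{p-gen}\\
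\Re p&=-\sigma+\frac1{2\pi}\int_\Gamma\log|1+a(u)|\,\dd u-\sum_{k\in\bar k^+\cup\bar k^-}|\Im k-\sigma| .\label{Rep}
\end{align}
\end{prop}

\begin{proof}
The two sides of \eqref{logder} have the same principal parts and the same jump across $\Gamma$, and they vanish at infinity. Hence they coincide. Expanding to second order at $\lambda=+i\infty$, we find that $p$ exists and obtain \eqref{count} and \eqref{p-gen}. For \eqref{Rep}, take the real part of \eqref{p-gen}, integrate by parts and use \eqref{count}.
\end{proof}

Substituting \eqref{logder} into \eqref{a-def} gives an integral equation for $a$. We need two cases. Let $\Lambda(u)=\log(1+a(u+i\sigma))$ be the branch which is continuous for real $u\ne0$ and vanishes at $\pm\infty$.

\begin{cor}\label{C-rep}
Suppose that $\bar k^-=\emptyset$, and that either $\bar k^+=\{k\}$, or $\bar k^+=\emptyset$ and $k=i\sigma$. Then
\begin{equation}\label{Qk}
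Q_\pm(\lambda)=\left[(\lambda-k)\exp\Big(\frac1{2\pi i}\int\frac{\Lambda(u)\,\dd u}{u+i\sigma-\lambda}\Big)\right]^{\pm1},\qquad \pm(\Im\lambda-\sigma)>0,
\end{equation}
and therefore
\begin{equation}\label{ak}
a(u+i\sigma)=w(u+i\sigma)S(k-i\sigma-u)e^{(\K\Lambda)(u)},\qquad p=ik+\frac1{2\pi}\int\Lambda(u)\,\dd u .
\end{equation}
\end{cor}

\begin{proof}
By \eqref{count}, the jump of $\Lambda$ at $u=0$ is $0$ in the first case and $2\pi i$ in the second. After an integration by parts, \eqref{logder} is the logarithmic derivative of \eqref{Qk} in both cases.
\end{proof}

\begin{lemma}\label{L-univ}
For every $B\in\R$ there is $C$ such that $|a(\lambda)|\le C|w(\lambda)|$ for all $h$, all $Q$-pairs and all $\lambda$ with $\Re h+(\Im\lambda)^2\le B$.
\end{lemma}

\begin{proof}
Fix $\sigma$ with $\Re h+\sigma^2\le B$. The function $E(\zeta)=Q_+(\zeta+i\sigma)\,\overline{Q_-(\bar\zeta+i\sigma)}$ is holomorphic and bounded for $\Im\zeta\ge0$. For real $u$,
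\[
|E(u)|=|1+a(u+i\sigma)|,\qquad |a(u+i\sigma)|=|w(u+i\sigma)|\,|E(u+ic)| .
\]
Let $M=\sup_u\log|E(u+ic)|$. The Poisson inequality gives $M\le\sup\K\log(1+e^Me^{\beta(B-u^2)})$. This is a convolution of even functions decreasing in $|u|$, so the supremum is attained at $0$. Thus
\[
\int K(u)\log\big(e^{-M}+e^{\beta(B-u^2)}\big)\,\dd u\ge0 .
\]
The left side tends to $-\infty$ as $M\to\infty$, since $\int u^2K(u)\,\dd u=\infty$. Hence $M$ is bounded in terms of $B$.
\end{proof}

\section{Representations for the correlation function}\label{S-Rep}

\subsection{Brownian paths}

We use the Feynman--Kac representation of the Bose gas \cite{Gin}, with the delta interaction written as a local time. A \emph{leg} is a continuous path $\omega:[0,\beta]\to\R/L\mathbb Z$. A configuration consists of two $N$-point subsets $X$, $Y$ of the circle, a bijection $X\to Y$, and a leg from each point of $X$ to its image. The points of $X\cup Y$ are called \emph{endpoints}. Each leg is integrated with the unnormalized Brownian bridge measure of the generator $\partial_x^2$, and the configuration has the weight
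\begin{equation}\label{weight}
z^Ne^{-V},\qquad V=2c\sum_{\{\omega,\omega'\}}\int_0^\beta\delta\big(\omega(\tau)-\omega'(\tau)\big)\,\dd\tau\ge0 .
\end{equation}
For $Z_L$ we take $X=Y=X'$. For $F_L(x)$ we take $X=X'\cup\{0\}$ and $Y=X'\cup\{x\}$. In both cases $X'$ is integrated with $\sum_n\dd y_1\cdots\dd y_n/n!$.

The \emph{flux} through a point is the net number of times the legs cross it from left to right. In $Z_L$ it is a constant integer $m$, the winding number. In $F_L(x)$ it equals $m+1$ on $(0,x)$ and $m$ on $(x,L)$. We denote the parts of the traces with given $m$ by $Z_{L,m}$ and $F_{L,m}(x)$. The total displacement of the legs is $mL$ and $mL+x$ respectively.

Multiply the weight by the exponential of $s$ times the total displacement. By Galilean invariance, this replaces $H$ with $H+2is\mathbf P-s^2\mathbf N$, where $\mathbf P$ is the momentum. In particular, for complex $s$,
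\begin{equation}\label{twist}
\sum_mZ_{L,m}e^{smL}=\sum_{\text{Bethe states}}\ \prod_jw(\lambda_j+is).
\end{equation}
The next bound is a form of the complex rotation argument of \cite{MS}.

\begin{lemma}\label{L-MS}
Let $L_0>0$. For $L\ge L_0$, $0<x<L$ and $-1\le s\le1$, we have $Z_L\le e^{CL}$ and
\begin{equation}\label{MSb}
\sum_mZ_{L,m}e^{smL}+\sum_mF_{L,m}(x)e^{s(mL+x)}\le Ce^{Cs^2L}Z_L .
\end{equation}
\end{lemma}

\begin{proof}
Rescaling the circle to unit length shows that $Z_L$ increases with $L$. With \eqref{press}, this gives $0\le\log Z_L\le CL$ for chemical potentials up to $h+2$. By convexity, $\partial_h\log Z_L\le CL$ for chemical potentials up to $h+1$. The first sum in \eqref{MSb} is at most $Z_L(h+s^2)$ by \eqref{twist}. In a normalized $N$-particle state of definite momentum, $|\langle\Psi^\dagger(x)\Psi(0)\rangle|\le N/L$. So the second sum is at most $(T/L)\,\partial_hZ_L(h+s^2)$, and \eqref{MSb} follows.
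\end{proof}

Taking $s$ small and of either sign, we get for fixed $x$
\begin{equation}\label{m0}
Z_L-Z_{L,0}=O(e^{-\delta L})Z_L,\qquad F_L(x)-F_{L,0}(x)=O(e^{-\delta L})Z_L .
\end{equation}
Hence $L^{-1}\log Z_{L,0}\to p_0$, and
\begin{equation}\label{p1}
p_1:=\limsup_{L\to\infty}L^{-1}\log Z_{L,1}<p_0 .
\end{equation}

\subsection{Cuts}

Fix a small $\gamma>0$. We add to the configuration an independent Poisson process of unit rate on the circle, and call its points \emph{marks}. This does not change the total weights.
\begin{itemize}
\item A mark $y$ is a \emph{$0$-cut} if no leg visits $y$. Its wall is the constant path $\tau\mapsto y$.
\item A point $y\in X'$ is a \emph{$1$-cut} if no other endpoint lies within distance $2\gamma$ of it, periodic images included, and no leg meets the wall $\tau\mapsto y+\gamma(2\tau/\beta-1)$ at any time $\tau$.
\end{itemize}
At a $1$-cut, the leg that ends at $y$ lies to the left of the wall, and the leg that starts at $y$ lies to the right. Thus the flux near a $j$-cut is $j$. Only $j$-cuts occur in $Z_{L,j}$. In $F_{L,0}(x)$, the $1$-cuts lie in $(2\gamma,x-2\gamma)$ and the $0$-cuts lie in $(x,L)$.

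The walls are disjoint, and they divide the configuration into pieces. Legs in different pieces never meet, so they do not interact. Whether a point inside a piece is a cut depends only on that piece. The weight therefore factorizes over the pieces.

Let $\nu_j(t)$ be the total weight of the pieces between two consecutive $j$-cuts at distance $t$, in a region of flux $j$. Put $U_j=\sum_{k\ge1}\nu_j^{*k}$. The configurations in $Z_{L,j}$ with exactly $k\ge1$ cuts have weight $(L/k)\nu_j^{*k}(L)$. Summing over $k$ gives
\begin{equation}\label{Zren}
Z_{L,j}=Z^0_{L,j}+\big((t\nu_j)*(\mathbf1+U_j)\big)(L),\qquad j=0,1,
\end{equation}
where $Z^0_{L,j}$ is the weight of the configurations without cuts, and $\mathbf1$ is the unit of convolution.

Similarly, write $L=t+x$ and $F(t,x)=F_{L,0}(x)$. Let $R_{ij}(t,x)$ be the part of $F(t,x)$ with exactly $i$ cuts of type $0$ and $j$ cuts of type $1$. Removing everything between the first and the last cut of each type, we obtain
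\begin{equation}\label{Fren}
F=R_{00}+R_{10}*_t(\mathbf1+U_0)+R_{01}*_x(\mathbf1+U_1)+R_{11}*_t(\mathbf1+U_0)*_x(\mathbf1+U_1).
\end{equation}
The subscript shows the variable of the convolution. These representations are useful because cuts are abundant, whatever the density.

\begin{lemma}\label{L-cuts}
For every $M>0$ and every sufficiently small $\gamma$, there are $C$ and $\delta\in(0,1)$ with the following property. Let $W$ be any of $Z_{L,0}$, $Z_{L,1}$, $F_{L,0}(x)$, where $0<x<L$. Then the configurations with at most two cuts contribute at most $Ce^{-\delta L}W+Ce^{-ML}$ to $W$.
\end{lemma}

We prove this lemma in appendix~\ref{A-cuts}.

\section{Large-distance asymptotics}\label{S-As}

\subsection{Partition functions}

Let $\hat\nu_j(p)=\int_0^\infty e^{-pt}\nu_j(t)\,\dd t$. If $\hat\nu_j(p)>1$, then $\int_0^\infty e^{-pL}Z_{L,j}\,\dd L=\infty$ by \eqref{Zren}. Therefore
\begin{equation}\label{lower}
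\hat\nu_j(p)>1\quad\Longrightarrow\quad p\le p_j .
\end{equation}
A piece made of a single leg shows that $\nu_1(t)>0$ for $t>2\gamma$. Hence $p_1>-\infty$. From now on we take $M=2+|p_1|$ and a value of $\gamma$ for which lemma~\ref{L-cuts} holds.

\begin{prop}\label{P-ren}
For $j=0,1$ there is $\mu_j\in(0,\infty)$ such that
\begin{equation}\label{Uas}
e^{-p_jt}U_j(t)=\mu_j^{-1}+O(e^{-\delta t}),\qquad Z_{L,j}=e^{p_jL}\big(1+O(e^{-\delta L})\big)
\end{equation}
for all $t,L>0$. The numbers $p_j$ are real analytic in $(h,c)$.
\end{prop}

\begin{proof}
The functions $\nu_j$ are bounded near $0$, because $\nu_0(t)\le Z_t$ and $\nu_1$ vanishes there. Lemma~\ref{L-cuts} and the definition of $p_j$ then give
\begin{equation}\label{gap}
Z^0_{L,j}+\nu_j(L)\le Ce^{(p_j-\delta)L}.
\end{equation}
So $\hat\nu_j$ is finite and continuous near $p_j$, and $\hat\nu_j(p_j)\le1$ by \eqref{lower}. Suppose that $\hat\nu_j(p_j)<1$. Then $\hat\nu_j(p)<1$ for some $p\in(p_j-\delta,p_j)$, and $\nu_j^{*k}(t)\le Ce^{pt}\hat\nu_j(p)^{k-1}$. Now \eqref{Zren} gives $Z_{L,j}\le Ce^{pL}$, a contradiction.

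Thus $f(t)=e^{-p_jt}\nu_j(t)$ is a probability density bounded by $Ce^{-\delta t}$. Let $\mu_j$ be its mean and $\hat f(s)$ its Laplace transform. The transform of $\sum_{k\ge2}f^{*k}$ is $\hat f^2/(1-\hat f)$. In some half-plane $\Re s\ge-\delta'$, the function $\hat f$ tends to zero at infinity, is square integrable on vertical lines, and equals $1$ only at $s=0$. Shifting the contour of the inverse transform across this simple pole gives the first formula in \eqref{Uas}. The second follows from \eqref{Zren}.

Now vary $(h,c)$ near a point $(h_*,c_*)$, keeping $\gamma$ fixed. By \eqref{weight}, the left side of \eqref{gap} is log-convex in $(h,c)$. It is at most $Ce^{CL}$ in a neighborhood of $(h_*,c_*)$. By convexity, it is at most $Ce^{(p_j(h_*,c_*)-\delta/2)L}$ in a smaller one. Hence $\hat\nu_j$ is jointly holomorphic in $(p,h,c)$, and the equation $\hat\nu_j(p)=1$ has an analytic solution $\tilde p(h,c)$ by the implicit function theorem. The preceding paragraph applies with $\tilde p$ in place of $p_j$ and gives $Z_{L,j}\sim e^{\tilde pL}$. Thus $\tilde p=p_j$.
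\end{proof}

\subsection{Correlation function of fields}

\begin{proof}[Proof of theorem~\ref{T1}]
Let a tilde denote multiplication by $e^{-p_0t-p_1x}$. We work in the region $t>0$, $x\ge\gamma$. Equation \eqref{Fren} involves only values in this region, because $R_{01}$ and $R_{11}$ vanish for $x<4\gamma$.

By lemma~\ref{L-MS}, $\tilde F\le Ce^{\eta L}$ for some $\eta>0$. Lemma~\ref{L-cuts} then gives $\tilde R_{ij}\le Ce^{(\eta-\delta)L}$ for $i,j\in\{0,1\}$. The functions $e^{-p_jt}U_j(t)$ are bounded, so \eqref{Fren} implies
\[
\tilde F\le C(1+L)^2e^{\max(\eta-\delta,0)L}.
\]
As long as $\eta>\delta/2$, we may therefore replace $\eta$ with $\eta-\delta/2$. After finitely many steps we reach
\begin{equation}\label{Rdec}
\tilde R_{ij}(t,x)\le Ce^{-\delta(t+x)/2}.
\end{equation}

Put $r_j(x)=\int_0^\infty\tilde R_{1j}(t,x)\,\dd t$, and let $t\to\infty$ in \eqref{Fren}. Using \eqref{m0}, \eqref{Uas} and \eqref{Rdec}, we find
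\[
\lim_{L\to\infty}\frac{F_L(x)}{Z_L}=\frac{e^{-(p_0-p_1)x}}{\mu_0}\Big(r_0(x)+r_1(x)+\int_0^xr_1(x-y)e^{-p_1y}U_1(y)\,\dd y\Big).
\]
Since $\gamma$ can be arbitrarily small, the limit exists for all $x>0$. Applying \eqref{Uas} and \eqref{Rdec} once more, we arrive at \eqref{main} with
\begin{equation}\label{xi-p1}
\frac1\xi=p_0-p_1,\qquad A=\frac1{\mu_0\mu_1}\int_0^\infty r_1(x)\,\dd x .
\end{equation}
Configurations with two legs $0\to y\to x$ show that $A>0$. Finally, $p_0-p_1$ is positive by \eqref{p1} and analytic by proposition~\ref{P-ren}.
\end{proof}

\begin{remark}
We have also shown that the probability of winding number one is $e^{-L/\xi}(1+O(e^{-\delta L}))$.
\end{remark}

\section{Special case of a dilute gas}\label{S-Dil}

In this section we compute $p_1$ for $h<h_0$. We set $\kappa_0=\sqrt{-h}$ and assume that it is large. The threshold $h_0$ and the constants in the estimates $O(z)$ depend only on $T$ and on a positive lower bound for $c$.

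\subsection{Sum over Bethe states}

For positive integers $\bar n=(n_1,\dots,n_r)$ with sum $N$, define
\[
\Phi_j=L\lambda_j+\sum_{l=1}^rn_l\vartheta(\lambda_j-\lambda_l),\qquad
\mathcal G=\det_r\frac{\partial\Phi_j}{\partial\lambda_l},\qquad
Y_j=-e^{iL\lambda_j}\prod_{l=1}^rS(\lambda_j-\lambda_l)^{n_l}.
\]

\begin{prop}\label{P-Pois}
In each order in $z$,
\begin{equation}\label{Pois}
Z_{L,m}=\sum_{r\ge0}\frac1{r!}\sum_{\bar n}\ \sum_{m_1+\dots+m_r=m}\ \int_{\R^r}\mathcal G\prod_{j=1}^r\frac{(-1)^{n_j-1}}{n_j}\,w(\lambda_j)^{n_j}\,Y_j^{m_j}\,\frac{\dd\lambda_j}{2\pi},
\end{equation}
where $m_j\in\mathbb Z$.
\end{prop}

\begin{proof}
Take $s=-i\theta/L$ in \eqref{twist}. This adds $\theta$ to the right side of \eqref{BE}. The condition that the $I_j$ are distinct is imposed by the factor $\det(\delta_{I_j,I_l})$, which we expand over cycles. The sum over $I_1<\dots<I_N$ becomes a sum over $r$, $\bar n$ and unrestricted $I_1,\dots,I_r$, with the coefficient $\frac1{r!}\prod_j(-1)^{n_j-1}/n_j$. Equal quantum numbers give equal roots, so the equations now read $\Phi_j=2\pi I_j+\theta$.

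The vector $(n_j\Phi_j)$ is the gradient of a uniformly convex function, and $\Phi_j-L\lambda_j$ is bounded together with all its derivatives. Hence $\bar\lambda\mapsto\bar\Phi$ is a diffeomorphism of $\R^r$, and $\prod_jw(\lambda_j)^{n_j}$ is a Schwartz function of $\bar\Phi$. Poisson summation over $I_j$ produces the factors $e^{im_j(\Phi_j-\theta-\pi(N-1))}=(e^{-i\theta}Y_j)^{m_j}$. It remains to return to the variables $\lambda_j$ and to compare Fourier coefficients in $\theta$.
\end{proof}

As in \cite{KSV}, we expand $\mathcal G$ by the matrix-tree theorem. It is the sum over rooted forests on $\{1,\dots,r\}$, with a factor $L$ for each root and a factor $n_lK(\lambda_j-\lambda_l)$ for each vertex $j$ with parent $l$.

\begin{lemma}\label{L-err}
The terms of \eqref{Pois} with $\sum_j|m_j|\ge3$ form an absolutely convergent series, whose sum is $O(e^{-(3\kappa_0/2-1)L})$ as $L\to\infty$.
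\end{lemma}

\begin{proof}
We have
\[
\prod_jY_j^{m_j}=\pm\, e^{iL\sum m_j\lambda_j}\prod_{j<l}S(\lambda_j-\lambda_l)^{m_jn_l-m_ln_j}.
\]
Move all contours simultaneously to $\Im\lambda_j=\frac12\kappa_0\sgn m_j$. If $\sgn m_j=\sgn m_l$, then $\lambda_j-\lambda_l$ stays real. If $\sgn m_j>\sgn m_l$, then $\lambda_j-\lambda_l$ moves into the upper half-plane, and $S(\lambda_j-\lambda_l)$ occurs to a positive power. A forest contains $K(\lambda_j-\lambda_l)$ at most once. By \eqref{KS}, no pole is crossed. Since each vertex is a root or has one parent, the product of $\mathcal G$ and the $S$-factors is bounded by $(L+2N/c)^r\le r!\,e^{L+2N/c}$.

On the new contours, $|w(\lambda)|\le z^{3/4}e^{-\beta(\Re\lambda)^2}$. For $L\ge1$, the sum of $e^{-L\kappa_0\sum|m_j|/2}$ over the terms in question is at most $2^re^{-3(L-1)\kappa_0/2}$. Thus the series is bounded by
\[
e^{L-3(L-1)\kappa_0/2}\sum_{r\ge0}\Big(C\sum_{n\ge1}\big(z^{3/4}e^{2/c}\big)^n\Big)^r,
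\]
which converges for small $z$.
\end{proof}

\subsection{Sum over forests}

\begin{lemma}\label{L-tree}
Let $g$ and $\chi$ be continuous functions on $\R$ with $|g|\le2w$ and $|\chi|\le2$. Then the equation $\Lambda=\chi\log(1+ge^{\K\Lambda})$ has a unique solution with $\|\Lambda\|_\infty\le1$, and
\begin{equation}\label{forest}
\sum_{r\ge0}\frac1{r!}\sum_{\bar n}\int_{\R^r}\mathcal G\prod_{j=1}^r\frac{(-1)^{n_j-1}}{n_j}\,\chi(\lambda_j)g(\lambda_j)^{n_j}\frac{\dd\lambda_j}{2\pi}=\exp\Big(\frac L{2\pi}\int\Lambda(u)\,\dd u\Big).
\end{equation}
The series converges absolutely.
\end{lemma}

\begin{proof}
For small $z$, the map $\Lambda\mapsto\chi\sum_{n\ge1}\frac{(-1)^{n-1}}ng^ne^{n\K\Lambda}$ is a contraction of the unit ball. Expanding the exponential shows that its $d$-th iterate, applied to $0$, is the sum over rooted trees of height less than $d$, as a function of the position of the root. The same argument with absolute values bounds these sums by $Cw$. The sum over forests is the exponential of the sum over trees.
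\end{proof}

For $\Im k>-c/3$, let $\Lambda_k$ be the solution with $\chi=1$ and $g(u)=w(u)S(k-u)$. We introduce
\begin{equation}\label{Pi}
\Pi(k)=ik+\frac1{2\pi}\int\Lambda_k(u)\,\dd u,\qquad v(k)=(\K\Lambda_k)(k),\qquad \alpha(k)=-w(k)e^{v(k)} .
\end{equation}
The ratio $\Lambda_k(u)/S(k-u)$ is holomorphic in $k$ and bounded by $Cw(u)$. By \eqref{KS}, the functions $\Pi(k)-ik$ and $v(k)$ are therefore holomorphic and $O(z)$ in the whole half-plane, including the line $\Im k=c$. For real $k$ we have $\Lambda_k(k)=\log(1+\alpha(k))$, because $S(0)=-1$.

\begin{prop}\label{P-dil}
In the strip $0\le\Im k\le\kappa_0+\kappa_0^{-4}$, the function $1+\alpha$ has exactly one zero $i\kappa$. It is simple, $\kappa=\kappa_0+O(z)$ is real, and $p_1=\Pi(i\kappa)$.
\end{prop}

\begin{proof}
A zero satisfies $\beta(k^2+\kappa_0^2)-v(k)=2\pi in$ with integer $n$. In the strip, the real part of this equation gives $(\Re k)^2\le3\kappa_0^{-3}$. Hence $\Im k^2=O(\kappa_0^{-1/2})$ and $n=0$. By Rouch\'e's theorem there is one simple zero $k=i\kappa_0+O(z)$. It is purely imaginary, because $v(-\bar k)=\overline{v(k)}$.

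In $Z_{L,1}$, the terms not covered by lemma~\ref{L-err} have one $m_j$ equal to $1$ and all others equal to $0$. Denote their sum by $J$, and call the distinguished variable $k$. The factor $Y_j$ contributes $-e^{iLk}$ and replaces every $w(\lambda_l)$ with $w(\lambda_l)S(k-\lambda_l)$.

The sum over forests with one distinguished vertex at $k$ is the variational derivative of \eqref{forest} with respect to $\chi(k)$ at $\chi=1$. Put $f_k=1-e^{-\Lambda_k}$ and define $\cZ_k$ by $\cZ_k=1+\K(f_k\cZ_k)$. If $\psi=\phi+f_k\K\psi$, then $\int\psi=\int\cZ_k\phi$. We apply this twice. For the variation of $\Lambda$ with $\chi$, the source $\phi$ is $\Lambda_k$ times the variation of $\chi$. For $\psi=\partial_k\Lambda_k$, the source is $if_k(u)K(k-u)$. The results are
\[
J=-\frac L{2\pi}\int e^{L\Pi(k)}\Lambda_k(k)\cZ_k(k)\,\dd k,\qquad \Pi'(k)=i\cZ_k(k).
\]
An integration by parts now gives
\begin{equation}\label{J}
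J=\frac1{2\pi i}\int e^{L\Pi(k)}\frac{\alpha'(k)}{1+\alpha(k)}\,\dd k .
\end{equation}
Shift the contour to the upper edge of the strip. The residue is $e^{L\Pi(i\kappa)}$, where $\Pi(i\kappa)=-\kappa_0+O(z)$ is real. On the new contour, $\Re\Pi=-\kappa_0-\kappa_0^{-4}+O(z)$ is smaller. Together with lemma~\ref{L-err}, this shows that $Z_{L,1}\sim e^{L\Pi(i\kappa)}$.
\end{proof}

\subsection{The dilute $Q$-pair}

\begin{prop}\label{P-pair}
For $h<h_0$, there is exactly one $Q$-pair with $p=p_1$. It is given by \eqref{Qk} with $\sigma=0$, $k=i\kappa$ and $\Lambda=\Lambda_{i\kappa}$.
\end{prop}

\begin{proof}
For any $k$ with $\Im k>0$, define $Q_\pm$ by \eqref{Qk} with $\sigma=0$ and $\Lambda=\Lambda_k$. Their boundary values satisfy \eqref{QQ} on the real axis. Solving \eqref{QQ} for $Q_+(\lambda)$ or for $Q_-(\lambda)$, we continue both functions strip by strip to the whole plane, with the required behavior at infinity. The only denominator that can vanish is $Q_+(k)$. So the functions are entire if and only if
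\[
w(k)Q_+(k+ic)Q_-(k-ic)=-1 .
\]
The left side is $\alpha(k)$. For $\Im k<c$ this follows directly from \eqref{Qk}. For $\Im k\ge c$, relation \eqref{QQ} at $\lambda=k-ic$ gives $Q_-(k-ic)=1/Q_+(k-ic)$, which leads to the same expression. Thus $k=i\kappa$ gives a $Q$-pair, and $p=\Pi(i\kappa)=p_1$.

Conversely, take any $Q$-pair with $p=p_1$. By lemma~\ref{L-univ}, $|a|\le Cz^{3/4}e^{-\beta(\Re\lambda)^2}$ for $|\Im\lambda|\le\kappa_0/2$. Apply proposition~\ref{P-rep} with $\sigma=0$. Each point of $\bar k^\pm$ has $|\Im k|>\kappa_0/2$, so by \eqref{Rep} there are at most two such points. The integral in \eqref{count} vanishes, hence $\bar k^+=\{k\}$ and $\bar k^-=\emptyset$. By corollary~\ref{C-rep} and lemma~\ref{L-tree}, the pair is of the form just considered, with $\alpha(k)=-1$ and $\Pi(k)=p_1$. The last equation gives $k=i\kappa_0+O(z)$. Therefore $k=i\kappa$.
\end{proof}

\section{Correlation length}\label{S-CL}

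\subsection{Arbitrary chemical potential}

The expansions of section~\ref{S-Dil} are available only at small density. To go further, we need to know that $Q$-pairs cannot degenerate while $p$ stays bounded. Fix $c$ and $T$, and let $\mathcal S$ be the set of all triples $(Q_+,Q_-,h)$, where $h\in\mathbb C$ and $Q_\pm$ is a $Q$-pair for this $h$.

\begin{prop}\label{P-space}
The set $\mathcal S$ is a complex analytic space, locally of finite dimension. The functions $h$, $p$ and $Q_\pm(\lambda)$, $\lambda\in\mathbb C$, are holomorphic on it. The map $(h,p):\mathcal S\to\mathbb C^2$ is proper.
\end{prop}

The proof is in appendix~\ref{A-space}.

\begin{proof}[Proof of theorem~\ref{T2}]
For $|a|\le1/2$, the first equation in \eqref{NLIE} says that $\log(1+a)=\Lambda_{i\kappa}$. The second says that $\beta(\kappa^2+h)+v(i\kappa)=0$, which forces $\kappa=\kappa_0+O(z)$. So part (i) follows from propositions~\ref{P-dil} and~\ref{P-pair}.

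By proposition~\ref{P-ren}, $p_1(h)$ is holomorphic in a connected complex neighborhood $\mathcal O$ of the real axis. Let $\mathcal V$ be the subset of $\mathcal S$ on which $h\in\mathcal O$ and $p=p_1(h)$. By proposition~\ref{P-space}, the map $h:\mathcal V\to\mathcal O$ is holomorphic and proper. Its fibers are compact analytic sets whose points are separated by the holomorphic functions $Q_\pm(\lambda)$. By the maximum principle they are finite. It follows that $\mathcal V$ consists of isolated points, which lie over a discrete subset of $\mathcal O$, and of a finite branched covering of $\mathcal O$, possibly empty \cite{GR}.

By proposition~\ref{P-pair}, the fiber over each real $h<h_0$ is a single point. Hence the covering has exactly one sheet. The values $Q_\pm(\lambda)$ on this sheet are holomorphic functions of $h$ outside a discrete set. By properness, they are bounded near the points of this set and have a $Q$-pair as their limit there. So they are holomorphic in $\mathcal O$. This is the required family. Along it $p=p_1(h)$, and \eqref{xi} follows from \eqref{xi-p1}.
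\end{proof}

\subsection{Low temperature}

Let $\K_qf=\K(1_{[-q,q]}f)$. The ground state is described by the linear equations \cite{LL,KBI}
\begin{equation}\label{Lieb}
\varepsilon=u^2-h+\K_q\varepsilon,\qquad\varepsilon(\pm q)=0,\qquad \cZ=1+\K_q\cZ,\qquad D=\frac1{2\pi}\int_{-q}^q\cZ(u)\,\dd u .
\end{equation}
By a change of the unit of length, we may assume that $q=1$. Let $c_0$ be the given coupling constant. We keep $q=1$ and let $c$ vary in $[c_0,\infty)$. The norm of $\K_q$ on bounded functions is at most $\frac2\pi\arctan(1/c_0)<1$. So $h=h(c)$ and $D=D(c)$ are analytic in $c$, and they tend to $1$ and $1/\pi$ as $c\to\infty$.

We work with the second case of corollary~\ref{C-rep}, that is, with the equation
\begin{equation}\label{free}
b(u)=w(u+i\sigma)S(-u)e^{(\K\log(1+b))(u)},\qquad p=-\sigma+\frac1{2\pi}\int\log(1+b(u))\,\dd u .
\end{equation}
The logarithm is continuous for $u\ne0$ and vanishes at $\pm\infty$.

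\begin{prop}\label{P-low}
Let $\sigma=T/(2D)$. There is $T_0>0$ such that for $T\le T_0$ and all $c\ge c_0$, equation \eqref{free} has a solution with $p_0-p=T/(4D)+O(T^2)$. At fixed $T$, the number $p$ is analytic in $c$, and $\|\log(1+b)\|_1$ is bounded uniformly in $c$.
\end{prop}

\begin{proof}
All estimates are uniform in $c\ge c_0$. We have $\varepsilon'=2u+\K_q\varepsilon'$, and $\K_q$ preserves the set of odd functions that are nonnegative for $u>0$. Hence $\varepsilon'(u)\ge2u$ for $u\ge0$. So $\varepsilon<0$ exactly on $(-1,1)$, and $|\varepsilon(u)|\ge d(u):=\big||u|-1\big|$. Let
\[
\varphi(u)=\pi\sgn u-\frac1D\int_0^u\cZ(u')\,\dd u' .
\]
Then $\varphi(\pm1)=0$, $|\varphi|\le Cd$, and
\begin{equation}\label{phi}
\varphi=\pi\sgn u-\vartheta(u)-u/D+\K_q\varphi .
\end{equation}
Indeed, both sides are odd, and they have the same derivative by \eqref{Lieb}.

We look for solutions of \eqref{YY} and \eqref{free} in the form $b_j=\exp(-\beta\varepsilon+\zeta_j)$ with $\zeta_j=ij\varphi+\eta_j$, where $j=0$ and $j=1$ respectively. We write
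\[
\log(1+b_j)=1_{[-1,1]}(-\beta\varepsilon+\zeta_j)+\rho(\zeta_j),\qquad
\rho(\zeta)=\log\big(1+e^{-\beta|\varepsilon|+\zeta\sgn\varepsilon}\big).
\]
Let $\zeta=it\varphi+\eta$ with $0\le t\le1$, $\eta$ continuous and $\|\eta\|_\infty\le1$, and let $T$ be small. Where $d\le\sqrt T$ we have $|\Im\zeta|<\pi/2$, and elsewhere the exponential in $\rho$ is small. So the principal logarithm may be used in $\rho$, it gives the required branch of $\log(1+b_j)$, and
\begin{equation}\label{rho}
|\rho|+|\partial_\zeta\rho|\le Ce^{-\beta d}.
\end{equation}
We have $\log w(u+i\sigma)=-\beta(u^2-h)-iu/D+T/(4D^2)$ and $S(-u)=e^{i\pi\sgn u-i\vartheta(u)}$. By \eqref{Lieb} and \eqref{phi}, it is enough to solve
\begin{equation}\label{eta}
\eta_j=(1-\K_q)^{-1}\Big(\frac{jT}{4D^2}+\K\rho(ij\varphi+\eta_j)\Big).
\end{equation}
By \eqref{Knorm} and \eqref{rho}, the right side is a contraction of the unit ball for small $T$, and $\eta_j=O(T)$. The fixed point is analytic in $c$ by the implicit function theorem. The bound on $\|\log(1+b_1)\|_1$ follows from \eqref{rho}. Since $\eta_0$ is real, $b_0=a_0$.

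Next, $\|\rho(\zeta_1)-\rho(\zeta_0)\|_1\le C\int e^{-\beta d}(d+T)\,\dd u=O(T^2)$. Hence $\eta_1-\eta_0=T\cZ/(4D^2)+O(T^2)$ by \eqref{eta}. As $\varphi$ is odd,
\[
p-p_0=-\frac T{2D}+\frac1{2\pi}\int_{-1}^1(\eta_1-\eta_0)\,\dd u+O(T^2)=-\frac T{4D}+O(T^2).\qedhere
\]
\end{proof}

\begin{proof}[Proof of theorem~\ref{T3}]
Fix a small $T$. We must show that the number $p$ of proposition~\ref{P-low} equals $p_1(h(c),c)$. Both are analytic in $c$, so it suffices to treat large $c$. We do this by joining the solution to the dilute one.

Consider the connected open set
\[
\Omega=\Big\{(h,\sigma)\in\R^2:\ \sqrt{\max(-h,0)}<\sigma<\Im\sqrt{h+2\pi iT}\Big\}.
\]
On it, $w(u+i\sigma)\ne1$ for all real $u$. Choose a connected open set $\Omega'$ with compact closure in $\Omega$, containing the point $(1,\pi T/2)$ and a small disc on which $h<h_0$. Recall that $h_0$ does not depend on $c\ge c_0$.

Put $b=w(u+i\sigma)S(-u)e^\eta$. As $c\to\infty$, the function $w(u+i\sigma)S(-u)$ tends uniformly to $-w(u+i\sigma)$. So for large $c$, and for $\eta$ in a fixed small ball, $|1+b|$ is bounded below uniformly on $\Omega'$. By \eqref{Knorm}, the map $\eta\mapsto\K\log(1+b)$ is then a contraction of this ball. We obtain a solution of \eqref{free}, and a number $P(h,\sigma)$ in place of $p$, which are analytic on $\Omega'$. Any solution with $\|\log(1+b)\|_1=O(1)$ as $c\to\infty$ has $\eta=O(1/c)$, and therefore coincides with this one.

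Let $(h,\sigma)$ lie in the small disc, and take the pair of proposition~\ref{P-pair}. By \eqref{NLIE}, as $c\to\infty$ we have $\kappa\to\kappa_0$ and $a+w\to0$ uniformly in the strip $0\le\Im\lambda\le\sigma$. Thus $i\kappa$ is the only zero of $1+a$ in this strip, and it is simple. So $\bar k^\pm=\emptyset$ for the line $\R+i\sigma$. By corollary~\ref{C-rep}, $a(u+i\sigma)$ solves \eqref{free} with $p=p_1$, and $\|\log(1+a(\cdot+i\sigma))\|_1=O(1)$. Hence, for large $c$, $P(h,\sigma)=p_1(h,c)$ on the disc. By analyticity this holds on all of $\Omega'$.

Finally, $(h(c),T/(2D(c)))\in\Omega'$ for large $c$, and the solution of proposition~\ref{P-low} also has $\|\log(1+b)\|_1=O(1)$. So its value of $p$ is $P=p_1(h(c),c)$. Now \eqref{lowT} follows from \eqref{xi-p1}.
\end{proof}

\section*{Conclusion}

We have found the decay rate of the thermal field correlation function of the Lieb--Liniger gas for all values of the parameters. The argument divides the work between two descriptions of the gas. The path representation has positive weights. It gives the form of the asymptotics and its analyticity at any density, without using integrability. The Bethe ansatz gives exact formulas, and its expansions are needed only at small density, where they converge. The functional equation \eqref{QQ} carries these formulas to all densities.

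Several questions are not settled here. The amplitude $A$ is given by \eqref{xi-p1} as a convergent path integral, but we have not expressed it through Bethe ansatz data. The $Q$-pair is singled out by continuation from the dilute gas, and we have not located its zeros at intermediate densities. Finally, the density correlation function is not covered. Its decay should be governed by a subleading term of $Z_{L,0}$, to which the positivity argument of section~\ref{S-As} does not apply.

\appendix

\section{Abundance of cuts}\label{A-cuts}

In this appendix we prove lemma~\ref{L-cuts}. It is enough to consider large $L$.

\subsection{Typical configurations}

Divide the circle into $\lfloor L\rfloor$ equal \emph{cells}. Call a cell \emph{irregular} if it contains two endpoints within distance $2\gamma$ of each other, or an endpoint within distance $2\gamma$ of its boundary. In the case of $F_{L,0}(x)$, the cells containing $0$ and $x$ are also called irregular. Let $I$ be the number of irregular cells. For a leg $\omega$, let $r(\omega)$ be $1$ plus the diameter of its lift to $\R$, and put $E=\sum_\omega r(\omega)^{3/2}$.

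We claim that there is $C_0$ such that, for all $B>0$ and $\gamma\le e^{-2B}$,
\begin{equation}\label{expmom}
\int z^Ne^{-V}e^{E+BI}\le e^{2B+C_0L}.
\end{equation}
The integral is over all configurations of $Z_L$ or of $F_L(x)$. By the Cauchy--Schwarz inequality, its square is at most
\[
\int(z^2/z_0)^Ne^{-2V}\cdot\int z_0^Ne^{2E+2BI}
\]
for any $z_0>0$. The first factor is the same trace with coupling constant $2c$ and another chemical potential. It is at most $e^{CL}$ by lemma~\ref{L-MS}.

In the second factor, the integral of $e^{2r^{3/2}}$ over the legs from $y$ to $y'$ is at most $Ce^{-\operatorname{dist}(y,y')}$, since the bridge measure has Gaussian tails. Group the bijections according to the cells in which the legs end. The sum over bijections is then at most $C^N\prod_ln_l!$, where $n_l$ is the number of points of $Y$ in cell $l$. The positions of $n$ points of $X'$ in a cell have volume at most $2^n/n!$. A fraction at most $Cn^2\gamma$ of this volume makes the cell irregular. The point $x$ adds a factor $n+1\le2^n$ in its cell. Hence the second factor is at most
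\[
Ce^{4B}\Big(\sum_{n\ge0}(Cz_0)^n\big(1+Cn^2\gamma e^{2B}\big)\Big)^{\lfloor L\rfloor}.
\]
A small $z_0$, independent of $B$, gives \eqref{expmom}. Consequently, outside a set of weight $e^{2B-ML}$,
\begin{equation}\label{typ}
E+BI\le C_1L,\qquad C_1=C_0+M .
\end{equation}

\subsection{Good blocks}

Let $b$ be a large multiple of $3$. Choose at least $L/(2b)$ disjoint \emph{blocks} of $b$ consecutive cells. A leg is \emph{internal} if it stays in one block and neither of its ends lies in the first or last cell of that block. All other legs are \emph{external}. A block is \emph{good} if
\begin{enumerate}
\item[(a)] it has no irregular cell;
\item[(b)] at most $b^2$ legs visit it;
\item[(c)] no external leg visits its middle third;
\item[(d)] in the case of flux $1$, its middle third contains an endpoint at distance more than $1$ from the ends of this third.
\end{enumerate}
These properties depend only on $X$, $Y$ and the external legs.

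Assume \eqref{typ}. Property (a) fails for at most $C_1L/B$ blocks. A leg visits at most $r/b+2\le3r^{3/2}$ blocks, so (b) fails for at most $3C_1L/b^2$ blocks. Properties (c) and (d) can fail only in a block visited by a leg with $r\ge b/4$. Such a leg visits at most $9r/b\le18(r/b)^{3/2}$ blocks, so there are at most $18C_1L/b^{3/2}$ blocks of this kind. We choose $b$ and then $B$ so large that at least $L/(4b)$ blocks are good.

\subsection{Creation of a cut}

Condition on $X$, $Y$ and the external legs. A change of the internal legs does not change the winding number, and internal legs of different blocks do not interact. Thus the internal legs and the marks of different blocks are conditionally independent. We show that a good block contains a cut with conditional probability at least $\eta=\eta(b,\gamma)>0$.

Let $X_0$ and $Y_0$ be the initial and final points of the $n\le b^2$ internal legs of the block. Since $V\ge0$, the normalizing constant of their conditional law is at most $n!\,(4\pi\beta)^{-n/2}$.

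We place an obstacle in the middle third. If the flux is $1$, it is the wall of an endpoint $y$ provided by (d). If the flux is $0$, it is the strip $[y-\gamma,y+\gamma]\times[0,\beta]$, where $y$ is a cell boundary in the interior of the middle third. By (c), the flux through a generic point $u$ near $y$ equals
\[
\#\{y'\in X_0:y'<u\}-\#\{y'\in Y_0:y'<u\}.
\]
So the increasing bijection $X_0\to Y_0$ joins only points on the same side of the obstacle. By (a), all these points are at distance at least $\gamma$ from the obstacle. They are also at distance at least $1$ from the ends of the block. Hence, for each of the $n$ bridges, the paths that stay in the block and avoid the obstacle have mass bounded below in terms of $b$ and $\gamma$.

Normalize the product of these restricted measures. Under it, the part of $V$ that involves the $n$ legs has mean bounded in terms of $b$ and $\gamma$. Indeed, at most $b^4$ pairs contribute. The density of a bridge at time $\tau$ is at most $C(\tau(\beta-\tau))^{-1/2}$, so its mean local time along any given path is bounded. By Jensen's inequality, the conditional probability that all legs avoid the obstacle is bounded below. For flux $1$, the point $y$ is then a cut. For flux $0$, a mark falls in $[y-\gamma,y+\gamma]$ with probability $1-e^{-2\gamma}$, and such a mark is a cut.

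Thus, whenever there are at least $L/(4b)$ good blocks, the number of cuts dominates a binomial variable with that many trials and success probability $\eta$. It is at most two with conditional probability at most $Ce^{-\delta L}$. The remaining configurations violate \eqref{typ} and have weight at most $e^{2B-ML}$. This proves lemma~\ref{L-cuts}.

\section{The space of $Q$-pairs}\label{A-space}

In this appendix we prove proposition~\ref{P-space}.

\subsection{Local structure}

Take a point of $\mathcal S$. Choose $s>1$ so large that $Q_\pm$ has no zeros in $\pm\Im\lambda\ge s-1$. Let $\mathcal H_\pm$ be the Hardy space $H^2$ of the half-plane $\pm\Im\lambda>-s$. By the Paley--Wiener theorem, $\mathcal H=\mathcal H_+\oplus\mathcal H_-$ is the Hardy space of the strip $|\Im\lambda|<s$. We write
\begin{equation}\label{chart}
Q_\pm(\lambda)=(\lambda\pm2is)^{\pm1}\big(1+\phi_\pm(\lambda)\big).
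\end{equation}
Formula \eqref{logder} gives $\phi_\pm=O(1/\lambda)$, so $\phi_\pm\in\mathcal H_\pm$.

The difference of the two sides of \eqref{QQ} defines a holomorphic map $\Theta:\mathcal H_+\times\mathcal H_-\times\mathbb C\to\mathcal H$. Here $\phi_+\phi_-\in\mathcal H$, because one of the factors is bounded in each half of the strip.

Every zero of $\Theta$ near the given point is a $Q$-pair. Indeed, the condition on the zeros of $Q_\pm$ is open. Under it, \eqref{QQ} continues $Q_\pm$ strip by strip to entire functions with the right behavior at infinity. The continued values $Q_\pm(\lambda)$ depend holomorphically on $(\phi_\pm,h)$. So does $p$, by \eqref{p-gen}, since the sums over $\bar k^\pm$ are contour integrals of $\lambda Q_\pm'/Q_\pm$.

The derivative of $\Theta$ with respect to $(\phi_+,\phi_-)$ at the given point is
\[
(\psi_+,\psi_-)\mapsto m_+\psi_++m_-\psi_-+\dots,\qquad m_\pm=(\lambda\pm2is)^{\pm1}Q_\mp .
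\]
The omitted terms are bounded multiples of $w(\lambda)\psi_\pm(\lambda\pm ic)$, and they are compact by Montel's theorem. The norm of the $\mathcal H_\mp$-component of $m_\pm\psi_\pm$ is at most the $L^2$-norm of $(m_\pm-1)\psi_\pm$ on the line $\Im\lambda=\pm s$. This line is interior to the domain of $\psi_\pm$, and $m_\pm\to1$ on it, so these components are compact as well. What remains are the Toeplitz operators on $\mathcal H_\pm$ with symbols $m_\pm$ on the lines $\Im\lambda=\mp s$. The symbols are continuous, do not vanish, and tend to $1$ at infinity. Such operators are Fredholm \cite{BS}.

By the Lyapunov--Schmidt reduction, the zeros of $\Theta$ near the given point form an analytic subset of a finite-dimensional complex manifold. Point evaluations separate the tangent vectors, so local coordinates can be chosen among $h$ and the values $Q_\pm(\lambda)$. These are holomorphic in every chart. The next subsection shows that all charts define the same topology. Hence the charts are compatible.

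\subsection{Properness}

Consider a sequence in $\mathcal S$ along which $h$ and $p$ converge. By lemma~\ref{L-univ} and Montel's theorem, we may assume that $a\to a_*$ locally uniformly, with a uniform Gaussian bound in each horizontal strip. Take any line $\Gamma=\R+i\sigma$ free of zeros of $1+a_*$. By \eqref{Rep}, the points of $\bar k^\pm$ stay in a fixed strip. They are zeros of $1+a$, so they stay in a compact set and their number is bounded.

Now apply \eqref{logder} in the half-plane $\pm(\Im\lambda-\sigma)\ge1$. Uniformly along the sequence, the logarithmic derivative of $Q_\pm/\prod_{k\in\bar k^\pm}(\lambda-k)$ is bounded, and $Q_\pm'/Q_\pm=\pm1/\lambda+O(\lambda^{-2})$. Hence $Q_\pm$ is locally bounded and $Q_\pm=\lambda^{\pm1}(1+O(1/\lambda))$ there, again uniformly. Since $\sigma$ can be taken arbitrarily large of either sign, a subsequence converges locally uniformly to a $Q$-pair. By dominated convergence, the functions $\phi_\pm$ of \eqref{chart} converge in $\mathcal H_\pm$ for every $s$. Thus the subsequence converges in every chart around its limit, and the map $(h,p)$ is proper.

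\end{document}
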